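\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Weak soliton resolution for nonlinear Klein--Gordon equations without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We consider the Klein--Gordon equation in $n\geq3$ dimensions with a mass-supercritical, energy-subcritical nonlinearity, for data of any size and with no symmetry. For each solution that is bounded in the energy space, we find finitely many velocities, all below the speed of light, such that away from the corresponding rays the solution converges to a free wave in the energy norm. Along a subsequence of any sequence of times, the rest of the solution resolves into boundedly many nonradiative solutions and a term concentrated at the threshold frequencies. When $n\geq5$ this last term is absent. Examples include all global solutions of the focusing cubic equation in three dimensions, and all solutions of some saturated equations.
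\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}
A global solution of a nonlinear dispersive equation is expected to break up into radiation and finitely many localized objects moving with constant velocities. This expectation, the \emph{Soliton Resolution Conjecture}, contains two problems. The first belongs to scattering theory: to show that the localized objects exist, that they have asymptotic velocities, and that everything else is free. The second is to identify them as solitons.

The first problem is known as \emph{weak soliton resolution}. For the nonlinear Schr\"odinger equation (NLS), Tao \cite{T07} formulated it in terms of compactness modulo translations. Hassell, Jia and Wu \cite[Conjecture 1.6]{HJW} formulated it as scattering away from finitely many points at space-time infinity.

In this work we treat the first problem for the nonlinear Klein--Gordon equation, for general data. We prove the second formulation in three or more dimensions, and both formulations in five or more. Our starting point is the method that Soffer and Wu \cite{SW} used for radial Schr\"odinger equations: the outgoing part of a solution is computed from the future, and the incoming part from the past.

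\subsection{Setting of the problem}
We consider
\begin{equation}\label{KG}
\partial_t^2u-\Delta u+u=f(u),\qquad (u,u_t)\in C([0,\infty);H^1\times L^2(\R^n)),\qquad n\geq3 .
\end{equation}
The function $u$ takes values in $\R^\nu$, so real and complex fields are both included.

\begin{assumption}\label{A1}
$f=\nabla F$ with $F\in C^2(\R^\nu)$, $F(0)=0$, $f(0)=0$, and
\[
|f'(u)|\leq C|u|^{p-1}\qquad\text{for some}\quad 1+\tfrac4n<p<1+\tfrac4{n-2}.
\]
\end{assumption}

No sign condition is imposed. Let $P=-i\nabla_x$, $H_0=\langle P\rangle=\sqrt{1-\Delta}$ and $\psi=H_0u+iu_t$. Then $\|\psi\|_2^2=\|u\|_{H^1}^2+\|u_t\|_2^2$, and \eqref{KG} becomes
\begin{equation}\label{HW}
i\partial_t\psi=H_0\psi-f(u).
\end{equation}

\begin{assumption}\label{A2}
$E:=\sup_{t\geq0}\|\psi(t)\|_2<\infty$.
\end{assumption}

The velocity operator of the free flow is $\vv=P/\langle P\rangle$. For $|v|<1$ let $\xi_v=v/\sqrt{1-|v|^2}$. This is the frequency with group velocity $v$, that is, the threshold for an observer moving with velocity $v$.

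A solution $\Psi$ of \eqref{HW} on the whole time axis is \emph{nonradiative} if it is bounded in $L^2$ and $e^{itH_0}\Psi(t)\rightharpoonup0$ as $t\to+\infty$ and as $t\to-\infty$. Standing waves and their Lorentz transforms are nonradiative.

\subsection{Statement of the result}

\begin{theorem}\label{thm1}
Let $n\geq3$ and let Assumptions \ref{A1} and \ref{A2} hold. There are $\psi_+\in L^2$ and a finite, possibly empty, set $\V\subset\{|v|<1\}$ such that $\psi_{wl}(t):=\psi(t)-e^{-itH_0}\psi_+$ has the following properties.
\begin{enumerate}[(i)]
\item For every $\delta>0$,
\[
\lim_{t\to\infty}\|\psi_{wl}(t)\|_{L^2(\dist(x/t,\V)>\delta)}=0 .
\]
\item Every sequence $t_k\to\infty$ has a subsequence along which
\begin{equation}\label{res}
\psi_{wl}(t_k)=\sum_{j=1}^J\Psi_j(0,\cdot-x_{j,k})+\sum_{v\in\V}z_{v,k}+o_{L^2}(1).
\end{equation}
Here $J\leq J_0(n,f,E)$, the $\Psi_j$ are nonzero nonradiative solutions, and $|x_{j,k}-x_{j',k}|\to\infty$ for $j\neq j'$. The limits $\lim_kx_{j,k}/t_k$ exist, and the set of these limits is exactly $\V$. The $z_{v,k}$ are bounded in $L^2$, and for every $\delta>0$
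\begin{equation}\label{thr}
\|\one(|x/t_k-v|>\delta)z_{v,k}\|_2+\|\one(|P-\xi_v|>\delta)z_{v,k}\|_2\to0 .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
The set $\V$ does not depend on the sequence of times, and it is empty exactly when $u$ scatters. By \eqref{thr} and the Bernstein and Sobolev inequalities, the contribution of $z_{v,k}$ to $u$ tends to zero in $L^s$ for $2<s\leq 2n/(n-2)$.
\end{remark}

In five or more dimensions the resolution is complete in the energy norm.

\begin{theorem}\label{thm2}
If in addition $n\geq5$, then \eqref{res} holds with $z_{v,k}=0$. Consequently, for every $\epsilon>0$ there are $R$ and $T$ with the following property. For each $t\geq T$ there are at most $J_0$ points $x_j$, with $\dist(x_j/t,\V)\leq\epsilon$, such that
\begin{equation}\label{tight}
\|\psi_{wl}(t)\|_{L^2(\R^n\setminus\bigcup_jB(x_j,R))}+\|\one(|P|>R)\psi_{wl}(t)\|_2\leq\epsilon .
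\end{equation}
\end{theorem}

The basic example for Theorem \ref{thm1} is $f(u)=u^3$ with $n=3$. There every forward global solution is covered; see Example \ref{ex1}. For the saturated interaction of Example \ref{ex2}, all finite energy data are covered.

\begin{remark}
We do not prove that the $\Psi_j$ are solitons, or that the threshold terms vanish when $n=3,4$. See Section \ref{epi}.
\end{remark}

\subsection{Review of previous works and outline of the proof}
For focusing powers, the dynamics of \eqref{KG} below the ground state energy was determined by Ibrahim, Masmoudi and Nakanishi \cite{IMN}. Nakanishi and Schlag \cite{NS} went slightly above that energy for the cubic equation in $\R^3$. Multi-solitons were constructed in \cite{CM}, and solutions near them were studied in \cite{CJ}. For general data, Soffer and Wu \cite{SWKG} constructed the free channel of Klein--Gordon type equations, and proved that the remainder is weakly localized when the interaction is localized around the origin. With damping the energy is a Lyapunov function, and much more is known \cite{Fe,BRS}. For the energy-critical wave equation, resolution along a sequence of times was proved in \cite{DJKM}.

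For NLS, Tao treated radial solutions in dimension three \cite{T04} and general solutions in dimensions $n\geq5$ \cite{T07}. The latter paper does not give asymptotic velocities. Soffer and Wu \cite{SW} proved weighted bounds on the localized part for radial data, $n\geq5$. Jia \cite{J} obtained scattering away from finitely many velocities for the $H^{1/2}$-critical NLS; see also \cite{HJW}. For the undamped equation \eqref{KG}, we know of no earlier result of the type of Theorems \ref{thm1} and \ref{thm2} for large data without symmetry.

The incoming/outgoing decomposition goes back to Enss \cite{En} and Mourre \cite{Mo}. In \cite{T04,SW} it is taken relative to the origin, where radial symmetry confines the interaction. In our problem the interaction sits on unknown trajectories, and a wave that leaves one of them may hit another. In addition, high frequencies all travel at nearly the same speed, so they need not escape from a moving center. Here is the {\bf outline of the proof}.
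\begin{enumerate}
\item Fix a direction and integrate the energy-momentum tensor over the orthogonal hyperplanes. The result is the Hessian of a function $\Phi$ of two variables, as for the Airy stress function of elasticity. By touching $\Phi$ with paraboloids, as in the theory of viscosity solutions, we prove that it is convex up to an error $O(\tau^{1-\kappa})$ at every scale $\tau$. This is the main new ingredient. It plays the role that the constructions of Graf \cite{Gr} and Derezi\'nski \cite{De} play in $N$-body scattering.
\item It follows that slabs with little energy are transported along rays through the space-time origin. In such slabs the interaction is of short range, and on average the waves have velocity $x/t$.
\item At a given time we cut space into boundedly many such slabs. For waves with velocity different from $x/t$, one half of each slab is outgoing and the other half is incoming. We follow the first half into the future and the second into the past, but only for a time comparable to the width of the slab. There step 2 shows that they are negligible.
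\item A wave with velocity $x/t\notin\V$ is outgoing forever, so it belongs to the free channel. Only the thresholds remain. When $n\geq5$ we remove them by pairing the past and future Duhamel formulas, as in \cite{T07}, and using the small volume of a neighborhood of the threshold, as in \cite{SW}.
\end{enumerate}

\section{Preliminaries}

\subsection{Setup}
Implicit constants may depend on $n$, $f$ and $E$. The letter $c$ in an exponent denotes a small positive constant. We write $\langle a,b\rangle=\int\bar a\cdot b\,dx$, and $\Pi_N$ is a smooth projection to $|P|\lesssim N$, $N\geq1$. Put
\[
s_0=\max(1,2/p),\qquad \gamma=n(1/s_0-1/2).
\]
Then $\gamma\geq3/2$, and $\gamma>2$ when $n\geq5$. By Sobolev embedding, $f(u(t))$ is bounded in $L^{s_0}\cap L^{(p+1)/p}$.

\begin{lemma}\label{free}
The free flow satisfies the following estimates.
\begin{enumerate}
\item {\bf Dispersive Estimate.}
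\begin{equation}\label{disp}
\|\Pi_Ne^{-itH_0}h\|_{L^{s_0'}\cap L^\infty}\lesssim N^C\langle t\rangle^{-\gamma}\|h\|_{s_0}.
\end{equation}
\item {\bf Strichartz Estimate.} If $n-1\leq m\leq n$, $2<q\leq\infty$, $\frac2q=m(\frac12-\frac1r)$ and $\sigma=\frac{m+2}2(\frac12-\frac1r)$, then
\begin{equation}\label{stri}
\|e^{-itH_0}\varphi\|_{L^q_tH^{-\sigma,r}_x}\lesssim\|\varphi\|_2 .
\end{equation}
\item {\bf Off-Cone Estimate.} Let $b\in C_c^\infty(\R^n)$, $\supp\varphi\subset A$ and $d\geq\max(1,\delta|s|)$. Let $G$ be the set of points at distance at least $d$ from $A+s\supp b$. Then
\begin{equation}\label{off}
\|e^{-isH_0}b(\vv)\varphi\|_{L^2\cap L^\infty(G)}\lesssim_{b,\delta}d^{-2}\|\varphi\|_2 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
The first two estimates are standard; see \cite{GV,MNO}. For the third, write the convolution kernel as a sum of oscillatory integrals over $\langle\xi\rangle\sim N$, with phase $x\cdot\xi-s\langle\xi\rangle$. Suppose that $d(x):=\dist(x,s\supp b)\geq d$. The gradient of the phase has length at least $d(x)$, and its derivatives of order $j\geq2$ are $O(|s|N^{1-j})$. So each integration by parts gains $(Nd(x))^{-1}$, and the kernel is $O(d(x)^{-M})$ for every $M$. Young's inequality gives \eqref{off}.
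\end{proof}

Let $I_n=(2+\frac4n,\frac{2(n+1)}{n-2})$. Suppose that $\alpha_0\in I_n$ and that $(\alpha,\beta)$ is close to $(\alpha_0,\alpha_0)$. By \eqref{stri}, Sobolev embedding and interpolation, there is $\epsilon>0$ such that
\begin{equation}\label{sub}
\|H_0^{-1}e^{-itH_0}\varphi\|_{L^\alpha_tL^\beta_x}\lesssim\|\varphi\|_{H^{-\epsilon}} .
\end{equation}
We call these pairs \emph{subcritical}. They form an open set.

By Assumption \ref{A1} there is $m\in(n-1,n)$ with $(p-1)(m+2)/2\in I_n$. Fix $(q,r,\sigma)$ as in \eqref{stri} for this $m$, with $r$ slightly less than $2+4/m$. Then $\sigma<1/2$. Define $\alpha,\beta$ by $\frac{p-1}\alpha=1-\frac2q$ and $\frac{p-1}\beta=1-\frac2r$. Both $(q,r)$ and $(\alpha,\beta)$ are subcritical. Set
\[
X=L^q_tL^r_x,\qquad S=L^\alpha_tL^\beta_x,\qquad W=L^q_tH^{1/2,r}_x,\qquad \N^s=L^{q'}_tH^{s,r'}_x .
\]
By H\"older's inequality there are $\vartheta>0$ and a subcritical space $S_1$ such that
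\begin{equation}\label{hold}
\|u\|_S\leq\|u\|_{L^\infty_tL^{p+1}_x}^\vartheta\|u\|_{S_1}^{1-\vartheta}.
\end{equation}
Similarly $\|h\|_{L^{p+1}(A)}\lesssim\|h\|_{L^r(A)}^c\|h\|_{H^1}^{1-c}$ for any set $A$. Hence, if $h(t)$ is bounded in $H^1$ and $\|h\|_{X(I\times A)}\lesssim1$, then
\begin{equation}\label{avg}
\frac1{|I|}\int_I\|h(t)\|_{L^{p+1}(A)}\,dt\lesssim|I|^{-c}.
\end{equation}

Let $\D h=\int_0^tH_0^{-1}\sin((t-s)H_0)h(s)\,ds$. Duality and the Christ--Kiselev lemma \cite{CK} give, for solutions of $(\partial_t^2-\Delta+1)u=h$,
\begin{equation}\label{inh}
\|\psi\|_{L^\infty_tL^2_x}+\|u\|_{W\cap S\cap S_1}\lesssim\|\psi(t_0)\|_2+\|h\|_{\N^\sigma},\qquad\|\D h\|_X\lesssim\|h\|_{\N^0}.
\end{equation}
The second bound uses $2\sigma<1$. The fractional chain rule \cite{CW} and H\"older's inequality give
\begin{equation}\label{nl}
\|f(u)\|_{\N^{1/2}}\lesssim\|u\|_S^{p-1}\|u\|_W,\qquad
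\|f(u)-f(\tilde u)\|_{\N^0}\lesssim(\|u\|_S+\|\tilde u\|_S)^{p-1}\|u-\tilde u\|_X .
\end{equation}
The second of these holds on any space-time set.

We use the following facts from the Cauchy theory; see \cite{GV,IMN}. Solutions are unique, propagate with speed at most one, and satisfy the local conservation laws of energy and momentum. Under Assumption \ref{A2}, the norms in $W$, $S$ and $S_1$ are uniformly bounded on unit time intervals. If $\|\psi(t_0)\|_2$ is small, then the solution is global and $\sup_t\|\psi(t)\|_2\lesssim\|\psi(t_0)\|_2$. We apply the last fact to the tail of the data, and use $\|[H_0,\chi(x/t)]\|\lesssim1/t$ for smooth cut-offs $\chi$. This gives
\begin{equation}\label{ext}
\|\psi(t)\|_{L^2(|x|>(1+\delta)t)}\to0\qquad\text{for every }\delta>0 .
\end{equation}
Free waves satisfy \eqref{ext} as well.

Given a unit vector $\theta$, write $y=\theta\cdot x$, and let $x'$ denote the orthogonal variables. The \emph{cell} $Q_\rho(t_0,y_0)$ is the square $\{|t-t_0|\leq\rho,\ |y-y_0|\leq\rho\}$, or its preimage in space-time. A function $\zeta(t,y)$ is \emph{adapted} to this cell if it is supported there and $|\partial^j\zeta|\lesssim\rho^{-j}$ for $j\leq2$. Let
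\[
\E(t;y_0,\rho)=\int_{|y-y_0|\leq\rho}\big(|u_t|^2+|\nabla u|^2+|u|^2\big)\,dx .
\]
If $\rho\geq1$ and $\E(t_0;y_0,\rho)$ is small, we may cut off the data and use finite speed of propagation. This gives
\begin{equation}\label{slab}
\E(t;y_0,\rho/4)\lesssim\E(t_0;y_0,\rho)\qquad\text{for }|t-t_0|\leq\rho/4 .
\end{equation}
Finally, rescaling $y$ in the Gagliardo--Nirenberg inequality gives
\begin{equation}\label{GN}
\|h\|_{p+1}^{p+1}\lesssim\|\partial_yh\|_2^{(p-1)/2}\big(\|h\|_2+\|\nabla_{x'}h\|_2\big)^{(p+3)/2}.
\end{equation}

\subsection{Wave operators and limit solutions}
If $\hat\varphi\in C_c^\infty$, then $\langle f(u(s)),e^{-isH_0}\varphi\rangle=O(\langle s\rangle^{-\gamma})$ by \eqref{disp}. Therefore $\psi_+=w\text{-}\lim_{t\to\infty}e^{itH_0}\psi(t)$ exists. We obtain a past and a future formula:
\begin{align}
\psi_{wl}(t)&=e^{-itH_0}(\psi(0)-\psi_+)+i\int_0^te^{-i(t-s)H_0}f(u(s))\,ds,\label{past}\\
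\psi_{wl}(t)&=-i\int_t^\infty e^{-i(t-s)H_0}f(u(s))\,ds.\label{future}
\end{align}
The last integral converges weakly.

A bounded sequence $\varphi_k$ in $L^2$ is \emph{vanishing} if $\varphi_k(\cdot+x_k)\rightharpoonup0$ for every sequence $x_k$. In that case $\|\Pi_N\varphi_k\|_\infty\to0$ for each $N$, and so
\begin{equation}\label{van}
\|\Pi_N\varphi_k\|_{p+1}\to0,\qquad\|H_0^{-1}\varphi_k\|_{p+1}\to0 .
\end{equation}
Let $t_k\to\infty$. By \eqref{disp} and density, $e^{-it_kH_0}\varphi$ is vanishing for each $\varphi\in L^2$. Vanishing is preserved by a bounded Fourier multiplier. It is also preserved by multiplication by $\chi(x/t_k)$, $\chi\in C_c^\infty$, and by indicator functions of slabs with a fixed normal. Indeed, the translates of these factors map a fixed test function into a precompact set.

Given $t_k\to\infty$ and $x_k\in\R^n$, we may pass to a subsequence so that $\psi(t_k+t,\cdot+x_k)\rightharpoonup\Psi(t)$, locally uniformly in $t\in\R$. By Rellich's theorem and the local Strichartz bounds, $\Psi=H_0U+iU_t$ is a solution. We call it a \emph{limit solution}.

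\begin{lemma}\label{limit}
Every limit solution is nonradiative. There are $\eta,c_0>0$ such that every nonzero limit solution satisfies
\[
\sup_{t\leq0}\|U(t)\|_{p+1}>\eta,\qquad\inf_{t\in\R}\|\Psi(t)\|_2\geq c_0 .
\]
\end{lemma}

\begin{proof}
Let $\hat\varphi\in C_c^\infty$. Pair $\psi_{wl}(t_k+\tau)$ with $e^{-i\tau H_0}\varphi(\cdot-x_k)$. Use \eqref{past} if $\tau<0$ and \eqref{future} if $\tau>0$. Since free waves are vanishing, \eqref{disp} gives $|\langle\Psi(\tau),e^{-i\tau H_0}\varphi\rangle|\lesssim_\varphi|\tau|^{1-\gamma}$. So $\Psi$ is nonradiative.

Suppose that $\|U(t)\|_{p+1}\leq\eta$ for $t\leq0$. By \eqref{hold}, \eqref{inh} and \eqref{nl}, the norm $A$ of $U$ in $W\cap S_1$ on $[-T,0]$ satisfies
\begin{equation}\label{boot}
A\lesssim1+(\eta^\vartheta A^{1-\vartheta})^{p-1}A .
\end{equation}
If $\eta$ is small, continuity in $T$ gives $A\lesssim1$. Then $f(U)\in\N^\sigma$ on $(-\infty,0]$, so $e^{itH_0}\Psi(t)$ converges strongly as $t\to-\infty$. The limit is zero, and the small data bound forces $\Psi=0$. The second lower bound follows from the first and the small data bound.
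\end{proof}

\begin{lemma}\label{prof}
Every sequence $t_k\to\infty$ has a subsequence along which
\begin{equation}\label{pd}
\psi_{wl}(t_k)=\sum_{j=1}^J\Psi_j(0,\cdot-x_{j,k})+z_k .
\end{equation}
Here $J\leq J_0:=E^2/c_0^2$, the $\Psi_j$ are nonzero limit solutions at $(t_k,x_{j,k})$, the centers diverge from one another, and $z_k$ is vanishing.
\end{lemma}

\begin{proof}
Suppose that the current remainder is not vanishing. Then some translates of it have a nonzero weak limit along a subsequence. The new centers diverge from the earlier ones, so this limit is the initial value of a limit solution. Subtract it and repeat. Asymptotic orthogonality gives $\sum_j\|\Psi_j(0)\|_2^2\leq E^2$, so the process stops by Lemma \ref{limit}.
\end{proof}

\subsection{Estimates of the interaction term}
We first set aside the effect of the incoming free wave. Let $u_L$ be the free solution with the same initial data as $u$. For large $T_0$, its norm in $S\cap W$ on $[T_0,\infty)$ is small. A contraction in a small ball of $S\cap W$, with the metric of $X$, then solves
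\[
\tilde u=u_L+\D\big(\one_{t\geq T_0}f(\tilde u)\big).
\]
The function $\tilde u$ has bounded energy norm. On $[T_0,\infty)$ it is small in $S\cap W$, and $f(\tilde u)\in\N^{1/2}$. Put
\[
g=f(u)-\one_{t\geq T_0}f(\tilde u),\qquad\text{so that}\qquad u-\tilde u=\D g .
\]
The function $g(t)$ is bounded in $L^{s_0}\cap L^{(p+1)/p}$.

\begin{definition}
The cell $Q_\rho(t_0,y_0)$ is \emph{quiet} if $\rho\geq1$, $t_0-4\rho\geq T_0$, and $\|u\|_{L^\infty_tL^{p+1}_x(Q_{4\rho})}\leq\eta$.
\end{definition}

\begin{lemma}[Short Range Estimate]\label{quiet}
Let $\eta$ be small enough and $T_0$ large enough. If $Q_\rho$ is quiet and $\zeta$ is adapted to it, then
\[
\|u-\tilde u\|_{X(Q_\rho)}+\|\zeta g\|_{\N^\sigma}\lesssim\rho^{-c}.
\]
\end{lemma}

\begin{proof}
Let $\Omega=\{t_0-2\rho\leq t\leq t_0+\rho,\ |y-y_0|\leq2\rho+t_0-t\}$. Then $Q_\rho\subset\Omega\subset Q_{4\rho}$. At each time, let $\mathcal R$ restrict a function to the slice of $\Omega$, reflect it evenly across both faces, and cut it off within distance one of the slice. This operator is uniformly bounded on Lebesgue spaces and on $H^{1,r}$, and hence on $H^{1/2,r}$.

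Let $u^\sharp$ solve the linear equation with source $f(\mathcal Ru)$ and with the data of $u$ at time $t_0-2\rho$. By finite speed of propagation $u^\sharp=u$ on $\Omega$, so $\mathcal Ru=\mathcal Ru^\sharp$. Thus the norm of $\mathcal Ru$ in $W\cap S_1$ satisfies \eqref{boot} on every initial subinterval. It follows that
\begin{equation}\label{q1}
\|\mathcal Ru\|_W+\|f(\mathcal Ru)\|_{\N^{1/2}}\lesssim1,\qquad\|u\|_{S(\Omega)}\lesssim\eta^\vartheta .
\end{equation}

Put $\tau_j=t_0-2\rho+j\sqrt\rho$, $\Omega_j=\Omega\cap\{t\geq\tau_j\}$ and $a_j=\|u-\tilde u\|_{X(\Omega_j)}$. On $\Omega_{j+1}$ we have
\[
u-\tilde u=\D(\one_{t<\tau_j}g)+\D(\one_{\Omega_j}g).
\]
By \eqref{inh}, \eqref{nl} and \eqref{q1}, the second term has norm at most $a_j/2$ in $X$.

For $t\geq\tau_j$ the first term is a free wave with bounded energy norm. For $t\geq\tau_{j+1}$, its projection by $\Pi_N$ is $O(N^C\rho^{-1/4})$ in $L^\infty$, by \eqref{disp} and $\gamma\geq3/2$. We interpolate this bound with \eqref{sub} for a pair slightly smaller than $(q,r)$, and we use \eqref{sub} for the high frequencies. The norm in $X$ is then $O((N^C\rho^{-1/4})^c+N^{-\epsilon})$. Taking $N$ to be a small power of $\rho$ gives
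\[
a_{j+1}\leq a_j/2+C\rho^{-c}.
\]
Since $a_0\lesssim1$, after $\lfloor\sqrt\rho\rfloor$ steps we obtain the first bound.

By \eqref{nl} we now have $\|\zeta g\|_{\N^0}\lesssim\rho^{-c}$. By \eqref{q1}, $\|\zeta g\|_{\N^{1/2}}\lesssim1$. As $\sigma<1/2$, interpolation gives the second bound.
\end{proof}

From now on $\eta$ and $T_0$ are fixed.

\subsection{Propagation estimates}
Fix $\theta$, and let $L=\frac12(|u_t|^2-|\nabla u|^2-|u|^2)+F(u)$. The energy density is $|u_t|^2-L$. The conservation laws read
\[
\partial_t(|u_t|^2-L)=\operatorname{div}(u_t\cdot\nabla u),\qquad
\partial_t(u_t\cdot u_y)=\operatorname{div}(u_y\cdot\nabla u)+\partial_yL .
\]
By the first law there is a Lipschitz, $C^1$ function $\Phi$ on $[0,\infty)\times\R$ with $\Phi(0,0)=0$ and
\[
\Phi_y(t,y)=\int_{\theta\cdot x<y}(|u_t|^2-L)\,dx,\qquad\Phi_t(t,y)=\int_{\theta\cdot x<y}u_t\cdot u_y\,dx .
\]
By the second law, for $(a_0,a_1)\in\R^2$,
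\begin{equation}\label{hess}
(a_0\partial_t+a_1\partial_y)^2\Phi=\int\Big(|a_0u_y+a_1u_t|^2+(a_0^2-a_1^2)L\Big)\,dx' .
\end{equation}
In particular $\Phi$ is subharmonic:
\begin{equation}\label{lap}
\Phi_{tt}+\Phi_{yy}=\int(|u_t|^2+|u_y|^2)\,dx' .
\end{equation}
The equation also gives
\begin{equation}\label{box}
\tfrac12(\partial_t^2-\Delta)|u|^2=|u_t|^2-|\nabla u|^2-|u|^2+u\cdot f(u)=2L+O(|u|^{p+1}).
\end{equation}
Hence, if $\zeta$ is adapted to $Q_\rho\subset\{t\geq0\}$,
\begin{equation}\label{Lsmall}
\Big|\iint\zeta L\,dx\,dt\Big|\lesssim\rho^{-1}+\iint_{Q_\rho}|u|^{p+1}.
\end{equation}

\begin{lemma}[Coercivity Estimate]\label{coer}
There is $K=K(p)\geq1$ with the following property. Suppose that $Q_{K\ell}(t_0,y_0)\subset\{t\geq0\}$ and that
\[
\omega:=\ell^{-2}+\ell^{-1}\iint_{Q_{K\ell}}(|u_t|^2+|u_y|^2)
\]
is small enough. Then $\E(t;y_0,\ell)\lesssim\omega$ for all $|t-t_0|\leq\ell$.
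\end{lemma}

\begin{proof}
Put $M(\rho)=\sup_{|t-t_0|\leq\rho}\E(t;y_0,\rho)$. Let $16\ell\leq\rho\leq K\ell/2$. Test \eqref{box} with a nonnegative function that is adapted to $Q_\rho$ and equals one on $Q_{\rho/2}$. We find a time $t_1$ with $|t_1-t_0|\leq\rho/16$ and
\[
\E(t_1;y_0,\rho/2)\lesssim\omega+\rho^{-1}\iint_{Q_\rho}|u|^{p+1}.
\]
If the right side is small, \eqref{slab} shows that it also bounds $M(\rho/16)$, up to a constant.

For $\rho=K\ell/2$, apply \eqref{GN} to a cut-off of $u(t)$, and then Jensen's inequality in time. The right side is $O(\omega^{(p-1)/4})$. For smaller $\rho$, Sobolev embedding gives $M(\rho/16)\lesssim\omega+M(\rho)^{(p+1)/2}$. Choose an integer $i$ with $\frac{p-1}4(\frac{p+1}2)^i\geq1$. The claim follows with $K=2\cdot16^{i+1}$.
\end{proof}

\begin{proposition}[Convexity Estimate]\label{conv}
Let $0<\kappa<\frac{p-1}{2(p+3)}$. For all $Z_0,Z_1\in[0,\infty)\times\R$ and $0\leq\lambda\leq1$,
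\[
\Phi((1-\lambda)Z_0+\lambda Z_1)\leq(1-\lambda)\Phi(Z_0)+\lambda\Phi(Z_1)+C|Z_1-Z_0|^{1-\kappa}.
\]
\end{proposition}

\begin{proof}
Let $\Lambda\geq1$ be a Lipschitz constant of $\Phi$. We may assume that $\tau=|Z_1-Z_0|$ is large. Put $\ell=\tau^{1/2}$ and $d=\tau^{1-\kappa}\gg\ell$. Moving the segment forward in time by $3\Lambda d$ costs $O(d)$, so we may assume that it lies in $\{t\geq3\Lambda d\}$.

Choose orthonormal coordinates $(s,s')$ in which the segment is $[0,\tau]\times\{0\}$. Let $A(s)$ be the affine function that agrees with $\Phi$ at its ends. Let $\Phi_\ell$ be the convolution of $\Phi$ with a nonnegative mollifier of radius $\ell$. Consider
\[
G=\Phi_\ell-A(s)-\frac{s'^2}{d}-\tau^{-1-\kappa}s(\tau-s)\qquad\text{on }[0,\tau]\times[-2\Lambda d,2\Lambda d].
\]
It suffices to prove that $\max G\lesssim d$. Let $Z$ be a maximum point. Comparison with $s'=0$ shows that $|s'|\leq\Lambda d$ at $Z$. If $s$ is within $10K\ell$ of $0$ or $\tau$ at $Z$, then $G(Z)\lesssim d$ by the Lipschitz bound. We show that the other case cannot occur.

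In that case the disc $B(Z,10K\ell)$ lies in the rectangle, and
\begin{equation}\label{touch}
\partial_s^2\Phi_\ell(Z)\leq-2\tau^{-1-\kappa}.
\end{equation}
Moreover, the mean of $\Phi_\ell$ over the boundary of the disc exceeds $\Phi_\ell(Z)$ by at most $C\ell^2/d$. Since $\Phi_\ell$ is subharmonic, Green's formula bounds the integral of its Laplacian over $B(Z,5K\ell)$ by $C\ell^2/d$. By \eqref{lap}, Lemma \ref{coer} applies at $Z$ with $\omega\lesssim\ell/d=\tau^{\kappa-1/2}$. So $\iint_{Q_\ell(Z)}|u|^{p+1}\lesssim\ell\,\omega^{(p+1)/2}$.

We drop the square in \eqref{hess} and use \eqref{Lsmall}. This gives
\[
-\partial_s^2\Phi_\ell(Z)\lesssim\ell^{-3}+\ell^{-1}\omega^{(p+1)/2}\lesssim\tau^{-3/2}+\tau^{-1-\frac{p-1}4+\frac{p+1}2\kappa}.
\]
By the choice of $\kappa$, the right side is $o(\tau^{-1-\kappa})$. This contradicts \eqref{touch}.
\end{proof}

\begin{lemma}\label{rays}
The limit $\phi(a)=\lim_{t\to\infty}\Phi(t,at)/t$ exists, locally uniformly in $a\in\R$. The function $\phi$ is convex and Lipschitz. Put $h_a(t)=\Phi(t,at)-t\phi(a)$ and $\epsilon(t)=\sup_{|a|\leq4}|h_a(t)|/t$, so that $\epsilon(t)\to0$. Then
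\begin{equation}\label{slope}
|h_a(t')-h_a(t)|\leq C(t'-t)^{1-\kappa}+\epsilon(t')(t'-t)\qquad\text{for }0\leq t<t',\ |a|\leq4 .
\end{equation}
\end{lemma}

\begin{proof}
Let $h(t)=\Phi(t,at)$. For $\tau\leq\tau'\leq2\tau$, Proposition \ref{conv} gives
\begin{equation}\label{mono}
\frac{h(t\pm\tau)-h(t)}\tau\leq\frac{h(t\pm\tau')-h(t)}{\tau'}+C\tau^{-\kappa}.
\end{equation}
The errors are summable over dyadic scales. So \eqref{mono} holds for all $\tau'\geq\tau$ with $t\pm\tau'\geq0$. With $t=0$ it shows that the bounded function $h(\tau)/\tau$ converges. Uniformity follows from the Lipschitz bound, and convexity from Proposition \ref{conv}.

Inequality \eqref{mono} also holds for $h_a$. Take $\tau=t'-t$. With the plus sign at $t$ and $\tau'\to\infty$, we get the upper bound for $h_a(t')-h_a(t)$. With the minus sign at $t'$ and $\tau'=t'$, we get the lower bound.
\end{proof}

\begin{lemma}\label{prop}
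There are $\eta_1,\eta_2,c_1,c_2>0$ such that the following statements hold whenever $\rho\leq t_0/10$ and $|y_0|\leq3t_0$.
\begin{enumerate}
\item {\bf Flatness Criterion.} Suppose that $\rho$ is large, and that $\Phi$ is within $\eta_1\rho$ of an affine function on $Q_\rho(t_0,y_0)$. Then $Q_{c_1\rho}(t_0,y_0)$ is quiet.
\item {\bf Transport Estimate.} Suppose that $\E(t_0;y_0,\rho)\leq\eta_2$ and $|t_1-t_0|\leq\min(M_0\rho,t_0/10)$. If $\rho$ is large, depending on $M_0$, then $Q_{c_2\rho}(t_1,y_0t_1/t_0)$ is quiet.
\item {\bf Mean Velocity Estimate.} Uniformly over quiet cells $Q_\rho(t_0,y_0)$,
\begin{equation}\label{press}
\frac1\rho\iint_{Q_{\rho/2}}\Big|u_y+\frac ytu_t\Big|^2dx\,dt\to0\qquad\text{as }\rho\to\infty .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf Proof of 1.} Testing \eqref{lap} with an adapted function gives $\iint_{Q_{\rho/2}}(|u_t|^2+|u_y|^2)\lesssim\eta_1\rho$. Apply Lemma \ref{coer} with $K\ell=\rho/2$, and then Sobolev embedding.

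{\bf Proof of 2.} Let $(t,at)\in Q_{\rho/10}(t_1,y_0t_1/t_0)$. Then $|at_0-y_0|\leq\rho$ and $|a|\leq4$. By \eqref{slope},
\[
\Phi(t,at)-\frac t{t_0}\Phi(t_0,at_0)=h_a(t)-h_a(t_0)-\frac{t-t_0}{t_0}h_a(t_0)=o(\rho)
\]
as $\rho\to\infty$ with $M_0$ fixed. The hypothesis gives $\int_{|y-y_0|\leq\rho}|\Phi_{yy}(t_0,y)|\,dy\lesssim\eta_2$. So $\Phi(t_0,y)=A_0+A_1y+O(\eta_2\rho)$ on that interval. Hence $\Phi(t,y)=A_0t/t_0+A_1y+O(\eta_2\rho)$ on the new cell, and part 1 applies.

{\bf Proof of 3.} Let $\zeta\geq0$ be adapted to $Q_\rho$ and equal to one on $Q_{\rho/2}$. Use the variables $t$ and $a=y/t$. By \eqref{hess},
\[
\iint\zeta\Big(|u_y+au_t|^2+(1-a^2)L\Big)dx\,dt=\iint\partial_t^2\big[t\zeta(t,at)\big]\big(h_a(t)-h_a(t_0)\big)\,da\,dt .
\]
On the right, the first factor is $O(t_0\rho^{-2})$ and its support has area $O(\rho^2/t_0)$. The second factor is $o(\rho)$ by \eqref{slope}. So the right side is $o(\rho)$. The term containing $L$ is $o(\rho)$ by \eqref{Lsmall}, \eqref{avg} and Lemma \ref{quiet}.
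\end{proof}

\subsection{Incoming/outgoing decomposition}
Estimate \eqref{press} holds on average in time, and at one scale. We now convert it into a statement at a single time that covers all scales together.

\begin{proposition}\label{inout}
Let $|a_0|\leq2$ and $0<\delta<1/10$. Let $b\in C_c^\infty$ be supported in $\{|v|\leq2,\ \theta\cdot v\geq a_0+10\delta\}$. Let $t_k\to\infty$, and let $\varphi_k$ be a vanishing sequence supported in $\{|y/t_k-a_0|\leq\delta\}$. Then
\[
\langle\psi(t_k),b(\vv)\varphi_k\rangle\to0 .
\]
\end{proposition}

\begin{proof}
We may pass to subsequences freely. Constants may depend on $b$, $\delta$ and $\sup_k\|\varphi_k\|_2$.

\medskip\noindent{\bf The decomposition.} Fix a large integer $M$. Divide $\{|y/t_k-a_0|\leq\delta\}$ into $O(M)$ slabs, each of width at most $t_k/M$ and each with $\E\leq\eta_2$ at time $t_k$. We may assume that their number is constant, and that each width is either bounded or tends to infinity. Merge the slabs of bounded width into neighboring wide ones. Each resulting slab $\{y_k\leq y\leq y_k+D_k\}$ has $D_k\to\infty$ and $D_k\leq2t_k/M$. It has $\E\leq\eta_2$ once layers of a fixed width $R$ are removed at its two faces.

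Cut $\varphi_k$ sharply along the faces and the middle planes of these slabs. We claim that each piece $\varphi_k'$ satisfies
\begin{equation}\label{claim}
|\langle\psi(t_k),b(\vv)\varphi_k'\rangle|\leq CM^{-1}\|\varphi_k'\|_2+o(1),
\end{equation}
with $C$ independent of $M$. The pieces are orthogonal, so the sum of their norms is $O(M^{1/2})$. The proposition follows from \eqref{claim} by letting $M\to\infty$.

Write $t=t_k+s$ and $\lambda_k=D_k/100$.
\begin{itemize}
\item A piece in the left half of its slab is \emph{outgoing}. For it we take $0\leq s\leq\lambda_k$, $a_k=y_k/t_k$ and $\tilde y=y-a_kt$.
\item A piece in the right half is \emph{incoming}. For it we take $-\lambda_k\leq s\leq0$, $a_k=(y_k+D_k)/t_k$ and $\tilde y=a_kt-y$.
\end{itemize}
In both cases $\varphi_k'$ is supported in $\{0\leq\tilde y\leq D_k/2\}$, and $9\delta\leq\theta\cdot v-a_k\leq5$ on $\supp b$. Put $w_k(s)=e^{-isH_0}b(\vv)\varphi_k'$. Fix a large $\tau$, and let
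\[
\Gamma=\{\tau\leq|s|\leq\lambda_k,\quad8\delta|s|\leq\tilde y\leq D_k/2+6|s|\},
\]
with the sign of $s$ chosen as above. By \eqref{off}, for $\tau\leq|s|\leq\lambda_k$ the wave $w_k(s)$ is $O(|s|^{-2})$ in $L^2\cap L^\infty$ outside $\Gamma$.

\medskip\noindent{\bf The region $\Gamma$ is quiet.} Take a point of $\Gamma$. The ray from the space-time origin through it meets $\{t=t_k\}$ at the coordinate $\tilde y\,t_k/t\in[0.9\tilde y,1.1\tilde y]$. Since $8\delta\tau\leq\tilde y\leq0.56D_k$, the interval of radius $\rho=\tilde y/2$ about this coordinate lies in $[R,D_k-R]$ for large $\tau$ and $k$. Also $|s|\leq\rho/(4\delta)$. By the Transport Estimate, the cell of radius $c_2\tilde y/2$ about our point is quiet.

So there are nonnegative functions $\zeta_i$, adapted to quiet cells of radii $\rho_i\gtrsim\tau$, such that $\zeta=\sum_i\zeta_i\leq1$ and $\zeta=1$ on $\Gamma$. Because $|s|\lesssim\tilde y$ on $\Gamma$, only $O(1)$ of the $\rho_i$ are needed in each dyadic range. Lemma \ref{quiet} gives
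\begin{equation}\label{wedge}
\|\zeta g\|_{\N^\sigma}\lesssim\sum_i\rho_i^{-c}\lesssim\tau^{-c}.
\end{equation}

\medskip\noindent{\bf Estimate of the Duhamel term.} We have
\[
\frac d{ds}\langle\psi(t_k+s),w_k(s)\rangle=-i\langle f(u(t_k+s)),w_k(s)\rangle .
\]
Consider first $|s|\leq\tau$. There $\|f(u)\|_{\N^{1/2}}\lesssim_\tau1$. So by \eqref{stri} the part $(1-\Pi_N)w_k$ contributes $O_\tau(N^{\sigma-1/2})$ to the time integral. The part $\Pi_Nw_k$ contributes $o(1)$ by \eqref{van}, since $w_k(s)$ is vanishing for each fixed $s$. Letting $N\to\infty$, we see that the total is $o(1)$.

For $\tau\leq|s|\leq\lambda_k$, write $f(u)=f(\tilde u)+\zeta g+(1-\zeta)g$. The first term contributes $o(1)$, since $f(\tilde u)\in\N^\sigma$ and $t\geq t_k/2$. The second contributes $O(\tau^{-c})$ by \eqref{wedge}. The third contributes $O(\tau^{-1})$, because it vanishes on $\Gamma$. As $\tau$ is arbitrary,
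\begin{equation}\label{const}
\langle\psi(t_k),w_k(0)\rangle=\langle\psi(t_k+s),w_k(s)\rangle+o(1),\qquad\text{uniformly for }|s|\leq\lambda_k .
\end{equation}

\medskip\noindent{\bf Averaging.} Let $Y=(\theta\cdot\vv-a_k)\psi$ and $w_k'=(\theta\cdot\vv-a_k)^{-1}w_k$. The free wave $w_k'$ is localized in the same way as $w_k$, and $\|w_k'\|_2\lesssim\|\varphi_k'\|_2$. Since $u$ is real, $\operatorname{Im}Y=-(u_y+a_ku_t)$. Therefore
\begin{equation}\label{split}
\langle\psi,w_k\rangle=\int\bar Y\cdot w_k'\,dx=2i\int(u_y+a_ku_t)\cdot w_k'\,dx+\int Y\cdot w_k'\,dx .
\end{equation}
We average this identity over $\lambda_k/2\leq|s|\leq\lambda_k$.

The corresponding part of $\Gamma$ is covered by $O(1)$ cells $Q_{\rho/2}$ with $Q_\rho$ quiet and $\rho\sim D_k$. On it $|y/t-a_k|\lesssim1/M$. By \eqref{press}, the average of the first term in \eqref{split} is at most $CM^{-1}\|\varphi_k'\|_2+o(1)$ in modulus.

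The second term oscillates. Indeed, by \eqref{HW},
\[
\frac d{ds}\int Y\cdot H_0^{-1}w_k'\,dx=-2i\int Y\cdot w_k'\,dx-i\int f(u)\cdot H_0^{-1}(\theta\cdot\vv+a_k)w_k'\,dx .
\]
The average of the left side is $O(1/\lambda_k)$. The average of the last term is $O(\lambda_k^{-c})$, by \eqref{sub} and \eqref{avg}. So the second term in \eqref{split} has average $o(1)$. Together with \eqref{const}, this proves \eqref{claim}.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2} and examples}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\V$ be the set of all limit points of $x_k/t_k$, over all sequences $(t_k,x_k)$ that produce a nonzero limit solution. By \eqref{ext}, each such sequence $x_k/t_k$ is bounded, and $\V\subset\{|v|\leq1\}$.

\medskip\noindent{\bf The set $\V$ is finite.} Fix $\theta$. Let $a\in[-1,1]$ be a point where the jump of $\phi'$ is less than a small constant $\eta_3$. Near $a$, the function $\phi(a')$ is within $\eta_3|a'-a|$ of an affine function. By Lemma \ref{rays}, if $\delta$ is small and $t$ is large, then $\Phi$ is within $C\eta_3\delta t$ of an affine function on $Q_{\delta t}(t,at)$. Choose $\eta_3$ with $C\eta_3\leq\eta_1$. By the Flatness Criterion and Lemma \ref{quiet},
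\[
\|u\|_{X(Q_{c_1\delta t}(t,at))}\leq\|\tilde u\|_{X([t/2,\infty)\times\R^n)}+C(\delta t)^{-c}\to0 .
\]
So $a\notin\theta\cdot\V$. The bounded monotone function $\phi'$ has only finitely many jumps of size at least $\eta_3$. Hence $\theta\cdot\V$ is finite. Taking $\theta$ to be each coordinate vector shows that $\V$ is finite.

\medskip\noindent{\bf The velocities are less than one.} Suppose that $v\in\V$ and $|v|=1$, and take $\theta=v$. By \eqref{hess}, the function $G=\Phi_t+\Phi_y$ satisfies
\[
(\partial_t+\partial_y)G=\int|u_t+u_y|^2dx'\geq0 .
\]
Therefore $G(t,y)$ lies between the two difference quotients $\pm\tau^{-1}[\Phi(t\pm\tau,y\pm\tau)-\Phi(t,y)]$. Let $t\to\infty$ and $y/t\to1$, with $\tau$ fixed. By \eqref{slope} and the Lipschitz bound, both quotients are $\phi(1)+O(\tau^{-\kappa})+o(1)$. Hence $G(t,y)\to\phi(1)$.

It follows that a limit solution with velocity $v$ satisfies $U_t+U_y=0$. Thus $U=U_0(x-t\theta)$, where $U_0\in H^1$ and $-\Delta_{x'}U_0+U_0=f(U_0)$. Put $A(y_0)^2=\int_{y>y_0}(|\nabla_{x'}U_0|^2+|U_0|^2)\,dx$. We test the equation with $U_0$ on $\{y>y_0\}$, and apply \eqref{GN} to the even reflection of $U_0$ across $\{y=y_0\}$. This gives
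\[
A(y_0)^2\lesssim\int_{y>y_0}|U_0|^{p+1}dx\lesssim A(y_0)^{(p+3)/2}.
\]
The function $A$ is continuous and tends to zero as $y_0\to+\infty$. Since $(p+3)/2>2$, it vanishes identically. So $U=0$, which is a contradiction.

\medskip\noindent{\bf Localization of the remainder.} Take the decomposition \eqref{pd}, along a subsequence on which each $x_{j,k}/t_k$ converges. Let $|v_0|\leq2$ and $|v_1|\leq1$. Assume that $(v_0,v_1)$ is not of the form $(v,v)$ with $v\in\V$. We claim that
\begin{equation}\label{micro}
\chi(x/t_k)b(\vv)z_k\to0\quad\text{in }L^2
\end{equation}
for real $\chi,b\in C_c^\infty$ supported close enough to $v_0$ and $v_1$ respectively.

The sequence $\varphi_k=\chi(x/t_k)^2b(\vv)z_k$ is vanishing. So $b(\vv)\varphi_k$ is asymptotically orthogonal to the translated profiles, and
\[
\|\chi(x/t_k)b(\vv)z_k\|_2^2=\langle z_k,b(\vv)\varphi_k\rangle=\langle\psi_{wl}(t_k),b(\vv)\varphi_k\rangle+o(1).
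\]

Suppose first that $v_0\neq v_1$. Take $\theta=(v_1-v_0)/|v_1-v_0|$ and $a_0=\theta\cdot v_0$. Proposition \ref{inout} gives $\langle\psi(t_k),b(\vv)\varphi_k\rangle\to0$. Also $\chi(x/t_k)b(\vv)e^{-it_kH_0}\psi_+\to0$, by \eqref{off} and the density of compactly supported functions. So \eqref{micro} holds.

Suppose next that $v_0=v_1\notin\V$. Choose $\theta$ and $\delta<1/100$ such that $|\theta\cdot(v-v_0)|>40\delta$ for all $v\in\V$. Let $\chi$ and $b$ be supported in $B(v_0,\delta)$. By Lemma \ref{prof} and \eqref{van},
\[
\|u(t)\|_{L^{p+1}(|y/t-\theta\cdot v_0|\leq40\delta)}\to0 .
\]
So $Q_{\delta t}(t,at)$ is quiet for $|a-\theta\cdot v_0|\leq3\delta$ and large $t$. For large $T$, the cone $\{t\geq T,\ |y/t-\theta\cdot v_0|\leq3\delta\}$ is covered by such cells, with $O_\delta(1)$ of them in each dyadic range of times. By Lemma \ref{quiet} there is a function $0\leq\zeta\leq1$, equal to one on this cone, with $\zeta g\in\N^\sigma$. Now \eqref{future} gives
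\[
|\langle\psi_{wl}(t_k),b(\vv)\varphi_k\rangle|\leq\int_{t_k}^\infty\big|\big\langle f(\tilde u)+\zeta g+(1-\zeta)g,\ e^{-i(t-t_k)H_0}b(\vv)\varphi_k\big\rangle\big|\,dt .
\]
The first two terms contribute $o(1)$ by \eqref{stri}. The support of $1-\zeta$ is at distance at least $2\delta t$ from $B(tv_0,\delta t)$. So the third term contributes $O(1/t_k)$ by \eqref{off}. This proves \eqref{micro}.

By \eqref{ext} and partitions of unity, \eqref{micro} holds for all $\chi,b\in C_c^\infty$ such that $\supp\chi\cap\supp b\cap\V=\emptyset$. For each $v\in\V$ choose a cut-off $\chi_v$ equal to one near $v$, with disjoint supports. Put $z_{v,k}=\chi_v(x/t_k)z_k$. Taking $b=1$ on the unit ball, we get $z_k=\sum_vz_{v,k}+o(1)$ and the first limit in \eqref{thr}. For the second limit, take $b$ vanishing near $v$ and use $\|[\chi_v(x/t),b(\vv)]\|\lesssim1/t$. Here we need $|v|<1$, so that $\xi/\langle\xi\rangle\to v$ forces $\xi\to\xi_v$. This proves \eqref{res} and \eqref{thr}. Since the sequence $t_k$ was arbitrary, part (i) follows.

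\medskip\noindent{\bf Every velocity occurs along every sequence.} Let $v\in\V$, and let $\delta$ be smaller than its distance to the other points of $\V$. The function $A(t)=\|u(t)\|_{L^{p+1}(|x-vt|\leq\delta t)}$ is continuous. By Lemma \ref{limit}, $\limsup_{t\to\infty}A(t)>\eta$.

Suppose that no profile in \eqref{pd} has velocity $v$. Then $A(t_k)\to0$. Let $t_k'$ be the first time after $t_k$ at which $A=\eta$. By Lemma \ref{prof}, along a subsequence of $t_k'$ there is a nonzero limit solution $U$ with velocity $v$. If $t_k'-t_k\to\infty$, then $\|U(t)\|_{p+1}\leq\eta$ for $t\leq0$, contrary to Lemma \ref{limit}. If $t_k'-t_k\to s<\infty$ along a subsequence, then $U(\cdot-s)$ is a nonzero limit solution with velocity $v$ along $t_k$, contrary to our supposition. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\mu\in C_c^\infty$ be real and equal to one near the origin. Put $\mu_{v,\epsilon}=\mu((P-\xi_v)/\epsilon)$ for $0<\epsilon<1$. The kernel of $\mu_{v,\epsilon}^2e^{-isH_0}$ is $O(\min(\epsilon^n,|s|^{-n/2}))$. By interpolation,
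\[
\|\mu_{v,\epsilon}^2e^{-isH_0}\|_{L^{s_0}\to L^{s_0'}}\lesssim_v\min(\epsilon^2,|s|^{-1})^\gamma .
\]
In $\langle\mu_{v,\epsilon}^2\psi_{wl}(t),\psi_{wl}(t)\rangle$, insert \eqref{past} in the second factor. The free term contributes $o(1)$, because $e^{itH_0}\psi_{wl}(t)\rightharpoonup0$. Then insert \eqref{future} in the first factor. Since $\gamma>2$,
\[
\limsup_{t\to\infty}\|\mu_{v,\epsilon}\psi_{wl}(t)\|_2^2\lesssim_v\int_0^\infty s\min(\epsilon^2,s^{-1})^\gamma\,ds\lesssim\epsilon^{2\gamma-4}.
\]
Also $\mu_{v,\epsilon}\Psi_j(0)\to0$ as $\epsilon\to0$. Hence $\lim_{\epsilon\to0}\limsup_k\|\mu_{v,\epsilon}z_k\|_2=0$. By \eqref{thr}, $z_k=\sum_v\mu_{v,\epsilon}z_k+o(1)$ for each small $\epsilon$. So $z_k\to0$.

Suppose that \eqref{tight} fails for some $\epsilon$. Then it fails with $R=k$ at some time $t_k\geq k$, for every admissible choice of points. This contradicts \eqref{res} with $z_{v,k}=0$.
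\end{proof}

\begin{example}[Example of Theorem \ref{thm1}]\label{ex1}
Let $n=3$, $\nu=1$ and $f(u)=|u|^{p-1}u$ with $7/3<p\leq3$. Every finite energy solution either blows up in finite positive time or satisfies the conclusions of Theorem \ref{thm1}.
\end{example}

\begin{proof}
Assumption \ref{A1} is clear. Cazenave \cite{Ca} proved that for $n\geq3$ and $1<p\leq n/(n-2)$, forward global solutions with this nonlinearity are bounded in $H^1\times L^2$.
\end{proof}

\begin{example}[Example of Theorems \ref{thm1} and \ref{thm2}]\label{ex2}
Let $n\geq3$ and $f(u)=\lambda|u|^2u/(1+|u|^2)$ with $0<\lambda<1$. Theorem \ref{thm1} applies to all data in $H^1\times L^2$, and so does Theorem \ref{thm2} when $n\geq5$.
\end{example}

\begin{proof}
We have $|f'(u)|\lesssim\min(|u|^2,1)\leq|u|^{p-1}$ for $1<p\leq3$, which gives Assumption \ref{A1}. Since $0\leq F(u)\leq\lambda|u|^2/2$, the conserved energy is at least $\frac{1-\lambda}2\|\psi\|_2^2$. So every solution is global and bounded.
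\end{proof}

\section{Application}
A nonradiative solution might itself split into several pieces at large times. We now show that this can be avoided by choosing the sequence of times. A solution $\Psi$ has the \emph{compactness property} if, for every real sequence $s_l$, suitable translates of $\Psi(s_l)$ have a convergent subsequence in $L^2$.

\begin{proposition}\label{cp}
Let $n\geq5$ and let Assumptions \ref{A1} and \ref{A2} hold. There is a sequence $t_k\to\infty$ such that
\[
\psi(t_k)=e^{-it_kH_0}\psi_++\sum_{j=1}^J\Psi_j(0,\cdot-x_{j,k})+o_{L^2}(1),
\]
where every $\Psi_j$ has the compactness property.
\end{proposition}

\begin{proof}
Choose a decomposition \eqref{pd} with the largest possible $J$. A limit solution that vanishes at one time vanishes identically. So for each fixed $s$, the sequence $\psi_{wl}(t_k+s)-\sum_j\Psi_j(s,\cdot-x_{j,k})$ is vanishing. By the proof of Theorem \ref{thm2}, it tends to zero in $L^2$.

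Given $s_l$, choose $k_l$ so large that $t_l'=t_{k_l}+s_l\geq l$ and this difference has norm at most $1/l$ at $s=s_l$. We may also require that $\Psi_j(s_l,\cdot-x_{j,k_l})$ has norm at most $1/l$ outside a ball $B_{j,l}$, and that these $J$ balls are at mutual distance at least $l$.

Apply Theorem \ref{thm2} to the sequence $t_l'$. By Lemma \ref{limit}, $\psi_{wl}(t_l')$ has norm at least $c_0/2$ on each ball for large $l$. So, along a subsequence, each ball stays within bounded distance of the center of some profile. There are at most $J$ profiles, so there is exactly one for each ball. It follows that $\Psi_j(s_l)$ is a translate of that profile, up to $o_{L^2}(1)$.
\end{proof}

\section{Epilogue}\label{epi}
For $n\geq5$, Proposition \ref{cp} reduces soliton resolution along a sequence of times to a rigidity statement: that solutions with the compactness property are Lorentz transforms of static solutions or standing waves. This amounts to excluding breathers. Our arguments use only the size of $f$ and the conservation laws, and they give no information on that question.

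For $n=3,4$, a further question is whether the threshold terms $z_{v,k}$ can carry energy. Such a term would be a cloud of vanishing amplitude that travels with a cluster and spreads more slowly than any free wave. The integral in the proof of Theorem \ref{thm2} diverges in these dimensions. The same borderline $n=4$ occurs in \cite{T07,SW}.

In dimensions one and two, the decay in \eqref{disp} is not integrable. The construction of $\psi_+$ and Lemmas \ref{limit} and \ref{quiet} would need different proofs there.

\end{document}
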